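# A short proof of the uniformity of the late points of random walk, and the sharp threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Miller and Sousi proved that the set left unvisited by random walk on $\mathbb Z_n^d$, $d\ge3$, at a fraction $\alpha$ of the cover time is close in total variation to an i.i.d. set when $\alpha$ is near $1$, and far from it when $\alpha<\alpha_0(d)$. We give a short proof, with a larger range of $\alpha$. Uniformity follows from a second-order Taylor expansion along the filtration of the walk and from the probabilities of avoiding one or two points. A refinement of the argument gives uniformity for all $\alpha>\alpha_0(d)$.

## 1. Results

Fix $d\ge3$ and put $N=n^d$. Run discrete-time simple random walk on $\mathbb Z_n^d$ from a uniform point, and let $U(t)$ be the set of sites not visited by time $t$. Let $G$ be the Green function of simple random walk on $\mathbb Z^d$, let $g=G(0)$, and let $p_d$ be the return probability. Set
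$$t_*=gN\log N,\qquad \alpha_0=\frac{1+p_d}{2},\qquad \alpha_1=\max\Big\{\alpha_0,\ \frac12+\frac1d\Big\}<1 .$$
It is classical that the expected cover time is $(1+o(1))t_*$; see [PRS, (1.1)].

Write $\mathrm{Ber}(p)$ for the law of the set containing each site independently with probability $p$. Given $\alpha>0$, let $m=\lceil N^{1-\alpha}\rceil$. Let $W$ be the unvisited set at the first time it has $m$ elements, and let $\mathrm{Unif}(m)$ be the uniform law on $m$-element sets. We write $\mathcal L$ for law and $\|\mu-\nu\|=\sup_A|\mu(A)-\nu(A)|$.

**Theorem 1.** *As $n\to\infty$, the distances*
$$\|\mathcal L(U(\alpha t_*))-\mathrm{Ber}(N^{-\alpha})\|\qquad\text{and}\qquad\|\mathcal L(W)-\mathrm{Unif}(m)\|$$
*both tend to $0$ if $\alpha>\alpha_1$, and both tend to $1$ if $0<\alpha<\alpha_0$.*

**Theorem 2.** *The first distance tends to $0$ for every $\alpha>\alpha_0$.*

### Previous work

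Miller and Sousi [MS, Theorems 1.1 and 1.2] proved Theorem 1 with the same $\alpha_0$ and with $\alpha_1$ replaced by
$$\frac{(\kappa-2)d+d\kappa}{(\kappa-2)(d+1)+d\kappa}\ \ge\ \frac{12}{13},\qquad \kappa=\min(d,6).$$
They define $t_*$ through excursions. Section 4.3 shows that our results cover their choice too.

The simplest proof I know of is by Olesker-Taylor and Sousi [OS]. It gives uniformity for $\alpha>\frac34(d-\frac23)/(d-1)$, which is also the best range I know of. It combines the Chen–Stein method, Lezaud's concentration inequality and several excursion lemmas quoted from [MS].

Prévost, Rodriguez and Sousi [PRS] used soft local times to show that $\alpha_0$ is the exact threshold for a weaker approximation, in which the unvisited set is sandwiched between two Bernoulli sets of slightly different densities.

### What is new

Sections 2–4 prove Theorem 1 without excursion decompositions, concentration inequalities, Harnack's inequality or a Poisson approximation theorem. The inputs are the textbook heat kernel, spectral gap and Green function facts listed in Section 3. The statements about $U$ and $W$ follow from a single proposition. Since $p_d\le p_3<0.35$, our $\alpha_1$ is smaller than the thresholds of [MS] and [OS] in every dimension.

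Theorem 2 shows that the total variation threshold at deterministic times is exactly $\alpha_0$. This answers that part of [MS, Question 1]. Its proof, in Section 5, is not needed for Theorem 1. For $W$ we claim only the range in Theorem 1.

Several ideas are borrowed. Lemma 3 is in the spirit of Lindeberg's replacement method. The spectral argument in Lemma 4 is that of Aldous and Brown [AB]. Counting adjacent unvisited sites when $\alpha<\alpha_0$ comes from [MS]. In Section 5, smoothing by the part already replaced is familiar from martingale central limit theorems [B], and bounding an $L^2$ norm through two independent copies follows Miller and Peres [MP].

## 2. An interpolation lemma

**Lemma 3.** *Let $(Z_x)$ be a finite family of real random variables. Let $\mathcal F_0\subset\dots\subset\mathcal F_k$ be $\sigma$-fields, with $\mathcal F_0$ trivial and every $Z_x$ measurable for $\mathcal F_k$. Let $\mu_j^x$ be the conditional law of $Z_x$ given $\mathcal F_j$, and put $\Delta_j(x)=\|\mu_j^x-\mu_{j-1}^x\|$. Then*
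$$\Big\|\mathcal L\big((Z_x)_x\big)-\bigotimes_x\mathcal L(Z_x)\Big\|\le\sum_{j=1}^k\sum_{x\ne y}\mathbb E[\Delta_j(x)\Delta_j(y)],$$
*where the inner sum is over ordered pairs.*

*Proof.* Put $\nu_j=\mathbb E\bigotimes_x\mu_j^x$. Then $\nu_0$ is the product of the marginals and $\nu_k$ is the joint law. Fix $j$ and a measurable $f$ with $0\le f\le1$. Set $h_x=\mu_j^x-\mu_{j-1}^x$ and
$$F(u)=\int f\,d\bigotimes_x(\mu_{j-1}^x+uh_x),\qquad 0\le u\le1 .$$
Thus $\nu_j(f)-\nu_{j-1}(f)=\mathbb E[F(1)-F(0)]$. Since $\mathbb E[h_x\mid\mathcal F_{j-1}]=0$, we have $\mathbb EF'(0)=0$.

The derivative $F''(u)$ is the sum over $x\neq y$ of the integrals of $f$ against $h_x\otimes h_y$ times a probability measure. The positive and negative parts of $h_x\otimes h_y$ each have mass $2\Delta_j(x)\Delta_j(y)$. Hence $|F''|\le2\sum_{x\ne y}\Delta_j(x)\Delta_j(y)$. Apply Taylor's formula and sum over $j$. ∎

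## 3. Avoiding a few points

Let $X$ be the stationary continuous-time walk with jump rate $1$ whose jump chain is our discrete walk. Let $\tau_x$ and $\tau_S$ be its hitting times, and put $V(s)=\{x:\tau_x>s\}$. We write $X[a,b]$ for its range during $[a,b]$ and $\mathbb P_z$ for its law started from $z$. Define
$$\theta(s)=e^{-s/(gN)},\qquad \ell=n^2\log^2n .$$

From now on $t=(\alpha+o(1))t_*$ is any deterministic sequence and $p=\theta(t)=N^{-\alpha+o(1)}$. If $t=\alpha t_*$, then $p=N^{-\alpha}$ exactly. Constants $c,C$ do not depend on $n$, which is assumed large. "With high probability" means with probability tending to $1$.

### Standard facts

Identify sites with points of $(-n/2,n/2]^d$. Let $q_s$ and $q_s^\infty$ be the continuous-time heat kernels from $0$ on the torus and on $\mathbb Z^d$. The spectral gap of the torus is at least $cn^{-2}$, and $q_s^\infty(x)\le C(1+s)^{-d/2}e^{-c|x|/\sqrt{1+s}}$. Fourier expansion and summation over translates by $n\mathbb Z^d$ give, respectively,
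$$|Nq_s(x)-1|\le Ce^{-cs/n^2}\quad(s\ge n^2),\qquad q_s(x)=q_s^\infty(x)+O(1/N)\quad(s\le n^2).\tag{1}$$
In particular,
$$|Nq_s(x)-1|\le N^{-10}\qquad(s\ge\ell).\tag{2}$$
Integrating (1) gives, uniformly in $x$,
$$G_n(x):=\int_0^\infty\big(q_s(x)-1/N\big)\,ds=G(x)+O(n^{2-d}).$$
Finally, $G(x)=c_d|x|^{2-d}+O(|x|^{-d})$ [LL, Theorem 4.3.1]. For $x\ne0$ we have $G(x)\le p_dg$, with equality when $x$ is a neighbour of $0$.

**Lemma 4.** *Fix $M$. Put $\gamma(S)=|S|^2/\sum_{x,y\in S}G(x-y)$. Uniformly for $1\le|S|\le M$ and $0\le s\le Mt_*$,*
$$\mathbb P(\tau_S>s)\le(1+O(\ell/N))\,e^{-s\gamma(S)/N}.$$
*If $|S|\le2$, this holds with equality.*

*Proof.* Use the inner product of the uniform probability measure, and write $\bar f$ for the mean of $f$. Let $P$ be the transition matrix of the discrete walk, and put $\mathcal E(f,h)=\langle f,(I-P)h\rangle$.

Let $\lambda$ be the minimum of $\mathcal E(f,f)/\langle f,f\rangle$ over nonzero $f$ vanishing on $S$, attained at a unit vector $\phi$. The test function $1_{S^c}$ gives $\lambda\le C/N$. The spectral gap then gives $1-\bar\phi^2\le Cn^2\lambda\le Cn^{2-d}$. By the spectral decomposition of the walk killed on $S$,
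$$\bar\phi^2e^{-\lambda s}\le\mathbb P(\tau_S>s)\le e^{-\lambda s}.$$

To estimate $\lambda$, let $v=\sum_{y\in S}G_n(\cdot-y)$ and $\Gamma=\sum_{x\in S}v(x)$. Then $\bar v=0$ and $(I-P)v=1_S-|S|/N$. Consequently $\mathcal E(v,v)=\Gamma/N$ and $\mathcal E(\phi,v)=-|S|\bar\phi/N$. Cauchy–Schwarz for $\mathcal E$ gives
$$\lambda\ge\bar\phi^2\,\frac{|S|^2}{N\Gamma}.$$
If $|S|\le2$, then $v$ is constant on $S$. So $1-|S|v/\Gamma$ vanishes on $S$ and has mean $1$, and this test function gives $\lambda\le|S|^2/(N\Gamma)$.

The lemma follows because $|S|^2/\Gamma=\gamma(S)+O(n^{2-d})$ and $s/N=O(\log n)$. ∎

### Consequences

All times below are $O(t_*)$. For a single site, $\mathbb P(\tau_x>s)=(1+O(\ell/N))\theta(s)$. Ignoring the first $\ell$ units of time and using (2), we get
$$\mathbb P_z(\tau_x>s)\le C\theta(s)\qquad\text{for all }x,z.\tag{3}$$
Subtracting the single-site estimates at two times gives
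$$\mathbb E|V(t-a)\setminus V(t+a)|\le Cp\,(a+\ell)\qquad(0\le a\le N).\tag{4}$$

Call two distinct sites *close* if their distance is at most $\log^2n$. Each site is close to $N^{o(1)}$ others. Call a set *separated* if it contains no close pair. Put
$$\beta(S)=|S|\ \text{ if $S$ is separated},\qquad \beta(S)=1/\alpha_0<2\ \text{ if $S$ is a close pair}.$$
In both cases, for bounded $|S|$, the bounds on $G$ give $g\gamma(S)\ge\beta(S)-O(\log^{-2}n)$. Hence $\mathbb P(\tau_S>s)\le C\theta(s)^{\beta(S)}$. More generally, for every function $\Phi\ge0$ of $(X_u)_{u\ge s}$,
$$\mathbb E\big[1_{\{\tau_S\ge s\}}\Phi\big]\le C\,\theta(s)^{\beta(S)}\,\mathbb E\Phi .\tag{5}$$
This is trivial for $s\le\ell$. For $s>\ell$, enlarge the event to $\{\tau_S>s-\ell\}$ and apply the Markov property and (2).

We can now pass between discrete and continuous time. Let $a=\sqrt N\log N$. By Chebyshev's inequality for the number of jumps, $V(t+a)\subset U(t)\subset V(t-a)$ with high probability. If $\alpha>\max\{1/2,2/d\}$, then $p(a+\ell)\to0$, so (4) gives $U(t)=V(t)$ with high probability. Also $N|\mathbb P(\tau_0>t)-p|\le Cp\ell\to0$. For such $\alpha$, therefore,
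$$\|\mathcal L(U(t))-\mathrm{Ber}(p)\|=\|\mathcal L(V(t))-\mathrm{Ber}(\mathbb P(\tau_0>t))\|+o(1).\tag{6}$$

## 4. Proof of Theorem 1

### 4.1 Uniformity

We show that the late hitting times themselves are asymptotically independent.

**Proposition 5.** *Let $\alpha>\alpha_1$, $T=t+2t_*$ and $Z_x=\min\{\max\{\tau_x,t\},T\}$. Then*
$$\Big\|\mathcal L((Z_x)_x)-\bigotimes_x\mathcal L(Z_x)\Big\|\to0.$$

*Proof.* Apply Lemma 3 with $k=\lceil T/\ell\rceil$ and $\mathcal F_j=\sigma(X_u:u\le j\ell)$ for $j\ge1$. Fix $j$, and put
$$s=(j-1)\ell,\qquad R=X[s,s+2\ell],\qquad \eta_x=\mathbb P(x\in R\mid\mathcal F_{j-1})+\mathbb P(x\in R\mid\mathcal F_j).$$

Define $Z'_x$ like $Z_x$, but ignoring visits during $[s,s+2\ell]$. It depends only on the path before time $s$, which is $\mathcal F_{j-1}$-measurable, and on the path after time $s+2\ell$. By (2), its conditional laws given $\mathcal F_{j-1}$ and given $\mathcal F_j$ are within $2N^{-10}$ of each other.

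If $Z_x\ne Z_x'$, then $\tau_x\ge s$, the site $x$ lies in $R$, and $x$ is not visited during $(s+2\ell,t]$. Bounding the conditional probability of the last event by (3), we obtain
$$\Delta_j(x)\le C\,1_{\{\tau_x\ge s\}}\,\theta((t-s)_+)\,\eta_x+2N^{-10}.$$
By the Markov property, $\eta_x$ is a function of $(X_u)_{u\ge s}$. Since $\Delta_j\le1$ and $\theta(s)\theta((t-s)_+)\le p$, inequality (5) gives, for $x\ne y$,
$$\mathbb E[\Delta_j(x)\Delta_j(y)]\le C\,p^{\beta(\{x,y\})}\,\mathbb E[\eta_x\eta_y]+4N^{-10}.$$

Now $|R|$ is at most one plus a Poisson variable of mean $2\ell$. By Jensen's inequality,
$$\sum_{x,y}\mathbb E[\eta_x\eta_y]\le4\,\mathbb E|R|^2\le C\ell^2.$$
Since $\eta_y\le2$, the same sum restricted to close pairs is at most $N^{o(1)}\ell$. The bound in Lemma 3 is therefore at most
$$Ck\big(p^2\ell^2+N^{o(1)}p^{1/\alpha_0}\ell+N^{-8}\big)\le N^{1+2/d-2\alpha+o(1)}+N^{1-\alpha/\alpha_0+o(1)}+o(1).$$
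This tends to $0$ because $\alpha>\alpha_1$. ∎

Let $\alpha>\alpha_1$. Since $V(t)=\{x:Z_x>t\}$, Proposition 5 and (6) give $\|\mathcal L(U(t))-\mathrm{Ber}(p)\|\to0$.

For $W$, choose $\alpha'$ with $\alpha_1<\alpha'<\min\{\alpha,1\}$ and apply the proposition at $t=\alpha't_*$. With high probability $V(T)=\varnothing$, by a first moment bound. Also $|V(t)|\ge m$ with high probability, because $|V(t)|$ is close in law to a binomial variable of mean $(1+o(1))N^{1-\alpha'}\gg m$.

Select the $m$ sites with the largest $Z_x$, breaking ties uniformly at random. On the two events above, this rule selects $W$. Applied to i.i.d. variables, it selects an exactly uniform set. Hence $\|\mathcal L(W)-\mathrm{Unif}(m)\|\to0$.

### 4.2 Non-uniformity

Let $\alpha<\alpha_0$ and $t=(\alpha+o(1))t_*$. Since $2\alpha_0>1$, we can choose $\alpha'$ with $\alpha<\alpha'<\min\{\alpha_0,2\alpha\alpha_0\}$. Let $Y$ count the edges with both ends in $V(\alpha't_*)$. An edge has $\gamma=1/(g\alpha_0)$, so Lemma 4 gives
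$$\mathbb EY=(1+o(1))\,dN^{1-\alpha'/\alpha_0}.$$
The union of two edges at distance more than $\log^2n$ has $\gamma=2/(g\alpha_0)+O(\log^{-2}n)$. Using Lemma 4 for these pairs of edges, and the probability for one edge for all other pairs, we get
$$\mathbb EY^2\le(1+o(1))(\mathbb EY)^2+N^{o(1)}\mathbb EY=(1+o(1))(\mathbb EY)^2.$$
So $Y\ge\mathbb EY/2$ with high probability.

With high probability $U(t)\supset V(\alpha't_*)$, by the law of large numbers for the number of jumps. Likewise $W\supset V(\alpha't_*)$ with high probability, since $\mathbb E|V(\alpha't_*)|=o(m)$. Thus both sets contain at least $\mathbb EY/2$ edges with high probability.

Under $\mathrm{Ber}(N^{-\alpha})$ or $\mathrm{Unif}(m)$, the expected number of edges is $O(N^{1-2\alpha})=o(\mathbb EY)$. By Markov's inequality, both distances tend to $1$. This proves Theorem 1. ∎

### 4.3 The normalisation of Miller and Sousi

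In place of $t_*$, [MS] use $t'=(D/H)\log N$. Here $D$ is the stationary mean duration of an excursion cycle across an annulus with radii $r_1=n^{2\varphi/\kappa}$ and $r_2=n^\varphi$, and $H$ is the probability that an excursion hits the centre.

An excursion that hits the centre visits it $g+O(r_2^{2-d})$ times on average. The walk spends a fraction $1/N$ of its time there, so $D/N=H\,(g+O(r_2^{2-d}))$. By the asymptotics of $G$, changing the entrance law alters $H$ only by a factor $1+O(1/r_1)$. Hence $t'=(1+O(1/r_1))t_*$, and Sections 4.1 and 4.2 apply to $t=\alpha t'$.

It remains to compare $p=\theta(\alpha t')$ with $N^{-\alpha}$ in the uniform regime. There [MS] choose $\varphi>0$ with $\varphi(\kappa-2)/\kappa>d(1-\alpha)$. As $\kappa\le6$, this gives $r_1\ge N^c\max\{1,N^{(1-\alpha)/2}\}$. The relative entropy of $\mathrm{Ber}(p)$ with respect to $\mathrm{Ber}(N^{-\alpha})$ is then $O(N^{1-\alpha}r_1^{-2}\log^2N)=o(1)$. Pinsker's inequality gives their statement with their time $t'$.

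## 5. The sharp threshold: proof of Theorem 2

We use the same interpolation with longer steps, and estimate the terms of order at least two in $L^2$.

By Theorem 1 we may assume $\alpha_0<\alpha<1$. We need one numerical fact, Watson's value $p_3=0.3405\ldots>1/3$ [W]. It ensures that $\alpha_0>2/d$ when $d=3$; for $d\ge4$ this inequality is automatic. In particular, (6) applies.

Fix $0<\delta<\alpha-\alpha_0$, and put $k=\lceil tpN^\delta\rceil$ and $L=t/k=N^{\alpha-\delta+o(1)}$. Then
$$pL\le N^{-\delta},\qquad \ell=o(L),\qquad L\le N,\qquad L^2/N\ge N^{p_d}.$$

**Lemma 6.** *Let $R,R'$ be the ranges of two independent walks run for time $2L$ from arbitrary sites. For each integer $b\ge1$, we have $\mathbb E|R\cap R'|^b\le C_b(L^2/N)^b$.*

*Proof.* Put $h(x)=\mathbb P_0(\tau_x\le2L)$. After hitting $x$, the walk stays there for one unit of time with probability $1/e$. So $h(x)\le e\int_0^{3L}q_u(x)\,du$, and (1) gives
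$$\sum_xh(x)^2\le e^2\int_0^{6L}u\,q_u(0)\,du\le C\int_0^{n^2}u(1+u)^{-d/2}\,du+\frac{CL^2}N\le\frac{CL^2}{N}.$$
For the last step, the integral is $O(\log n)$ if $d\ge4$ and $O(N^{1/3})$ if $d=3$. In both cases it is $O(N^{p_d})$.

By the strong Markov property,
$$\mathbb P_z(x_1,\dots,x_b\in R)\le\sum_{\pi}\prod_{i=1}^bh(x_{\pi(i)}-x_{\pi(i-1)}),$$
where $\pi$ ranges over permutations and $x_{\pi(0)}=z$. As a function of $(x_1,\dots,x_b)$, the right side has Euclidean norm at most $b!\,(\sum_xh(x)^2)^{b/2}$. Expand $\mathbb E|R\cap R'|^b$ and apply Cauchy–Schwarz. ∎

Let $\mathcal F_0$ be trivial and $\mathcal F_j=\sigma(X_u:u\le jL)$ for $j\ge1$. Let $\nu_j$ be the law of the set that, given $\mathcal F_j$, contains each $x$ independently with probability $\mathbb P(\tau_x>t\mid\mathcal F_j)$. By (6), it suffices to prove $\|\nu_k-\nu_0\|\to0$.

Both $\nu_{k-1}$ and $\nu_k$ are laws of subsets of $V(t-L)$ with mean size $\mathbb E|V(t)|$. By (4), each subset equals $V(t-L)$ outside an event of probability at most $CpL$. So $\|\nu_k-\nu_{k-1}\|\to0$.

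Now fix $1\le j<k$ and put
$$s=(j-1)L,\qquad r=t-jL\ge L,\qquad R=X[s,s+2L].$$
All constants below are uniform in $j$.

**Step 1: the conditional marginals.** Let $w=(1+N^{-10})\,\mathbb P(\tau_0>r-\ell)$. By (2), the probability under $\mathbb P_z$ of avoiding $x$ during $[\ell,r]$ lies between $(1-2N^{-10})w$ and $w$. By (3) and Lemma 4, the probability of doing so and also hitting $x$ by time $\ell$ is at most $Cw\,\mathbb P_z(\tau_x\le\ell)$. Since $\mathbb P_z(\tau_x\le\ell)\ge1/(2N)$, we get
$$w\big(1-C\,\mathbb P_z(\tau_x\le\ell)\big)\le\mathbb P_z(\tau_x>r)\le w .$$
Define
$$\rho_j(x)=1-1_{\{x\notin X[s,s+L]\}}\frac{\mathbb P_{X_{s+L}}(\tau_x>r)}{w},\qquad \rho_{j-1}(x)=\mathbb E[\rho_j(x)\mid\mathcal F_{j-1}].$$
Both are functions of $(X_u)_{u\ge s}$. For $i\in\{j-1,j\}$ they satisfy
$$\mathbb P(\tau_x>t\mid\mathcal F_i)=1_{\{\tau_x\ge s\}}\,w\,(1-\rho_i(x)),\qquad 0\le\rho_i(x)\le\min\{1,\,C\,\mathbb P(x\in R\mid\mathcal F_i)\}.\tag{7}$$

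**Step 2: extracting independent noise.** Put $\varepsilon=r/(2t)\le1/2$. Lemma 4 and $\ell=o(r)$ give $w\le\theta(r/2)$. Convexity of $\theta$ and $\theta(t/2)\le1/2$ give $\theta(r/2)\le1-\varepsilon$.

Given the walk, we may therefore sample sets $A$, $K_i$ and $D$, independently of each other and over sites, which contain $x$ with respective probabilities
$$1_{\{\tau_x\ge s\}}\frac{w}{1-\varepsilon},\qquad\rho_i(x),\qquad\varepsilon .$$
Put $B_i=A\cap K_i$. By (7), the set $A\setminus(B_i\cup D)$ has law $\nu_i$. Since $w/(1-\varepsilon)\le C\theta(t-s)$, inequality (5) gives, for the same $S$ and $\Phi$ as there,
$$\mathbb E[1_{\{S\subset A\}}\Phi]\le Cp^{\beta(S)}\,\mathbb E\Phi.\tag{8}$$

Let $\mathcal G=\sigma(\mathcal F_{j-1},A)$, and put $\chi_x=\varepsilon^{-1}1_{\{x\in D\}}-1$ and $\chi_S=\prod_{x\in S}\chi_x$. The $\chi_S$ are orthogonal and independent of $\mathcal G$. They satisfy $\mathbb E\chi_S^2\le\varepsilon^{-|S|}$ and $\mathbb E|\chi_x|\le2$.

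Let $B$ be any random set independent of $D$ given $\mathcal G$. The conditional law of $B\cup D$ has the following density with respect to the law of $D$:
$$f_B=\sum_{J}\mathbb P(B=J\mid\mathcal G)\prod_{x\in J}(1+\chi_x)=\sum_S\mathbb P(S\subset B\mid\mathcal G)\,\chi_S .$$
Let $f_B^{\ge2}$ be the part of the last sum with $|S|\ge2$. The terms with $|S|\le1$ are the same for $B_{j-1}$ and $B_j$, so
$$\|\nu_j-\nu_{j-1}\|\le\mathbb E|f_{B_j}^{\ge2}|+\mathbb E|f_{B_{j-1}}^{\ge2}|.\tag{9}$$
Fix $i\in\{j-1,j\}$, and write $B=B_i$ and $\rho=\rho_i$.

**Step 3: discarding close pairs and large sets.** Let $M=\lceil2/\delta\rceil$. Delete from $B$ every site close to another site of $B$. If at least $M$ sites remain, delete them all. Call the result $B'$.

We have $\mathbb E|f_B-f_{B'}|\le2\mathbb P(B\ne B')$. The linear terms of $f_B$ and $f_{B'}$ differ in $L^1$ by at most $2\mathbb E|B\setminus B'|$. Hence
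$$\mathbb E|f_B^{\ge2}-f_{B'}^{\ge2}|\le4\,\mathbb E|B\setminus B'|.$$
The size of $B\setminus B'$ is at most twice the number of close pairs in $B$, plus $M$ times the number of separated $M$-subsets of $B$. By (8), (7) and Jensen's inequality,
$$\begin{aligned}\mathbb E|B\setminus B'|&\le N^{o(1)}p^{1/\alpha_0}\,\mathbb E\sum_x\rho(x)+Cp^M\,\mathbb E\Big(\sum_x\rho(x)\Big)^M\\ &\le N^{o(1)}p^{1/\alpha_0}L+C(pL)^M .\end{aligned}\tag{10}$$
Here $(pL)^M\le N^{-2}$.

**Step 4: the $L^2$ bound.** Put $a(S)=\mathbb E[\prod_{x\in S}\rho(x)\mid\mathcal F_{j-1}]$, which is a function of $X_s$. The probability $\mathbb P(S\subset B'\mid\mathcal G)$ is at most $1_{\{S\subset A\}}a(S)$. It vanishes unless $S$ is separated and $|S|<M$. Orthogonality and (8) give
$$\mathbb E\big[(f_{B'}^{\ge2})^2\big]\le C\sum_{b=2}^{M}(p/\varepsilon)^b\,\mathbb E\sum_{|S|=b}a(S)^2 .$$

Take a second copy of the walk, conditionally independent given $\mathcal F_{j-1}$, with corresponding objects $\tilde\rho$, $\tilde R$ and $\tilde{\mathcal F}_i$. By (7),
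$$\sum_x\rho(x)\tilde\rho(x)\le C\,\mathbb E\big[\,|R\cap\tilde R|\ \big|\ \mathcal F_i\vee\tilde{\mathcal F}_i\big].$$
Jensen's inequality and Lemma 6 now yield
$$\mathbb E\sum_{|S|=b}a(S)^2\le\mathbb E\Big(\sum_x\rho(x)\tilde\rho(x)\Big)^b\le C(L^2/N)^b .$$
Moreover,
$$\frac{pL^2}{\varepsilon N}=\frac{2pL\,t}{(k-j)N}\le\frac{CN^{-\delta}\log N}{k-j}=o(1).$$
The term $b=2$ therefore dominates our bound, and
$$\mathbb E|f_{B'}^{\ge2}|\le\frac{CN^{-\delta}\log N}{k-j}.\tag{11}$$

**Conclusion.** Summing (9)–(11) over $j$ and using $kL=t$, we obtain
$$\sum_{j=1}^{k-1}\|\nu_j-\nu_{j-1}\|\le N^{1-\alpha/\alpha_0+o(1)}+CkN^{-2}+CN^{-\delta}\log^2N\longrightarrow0 .$$
This proves Theorem 2. ∎

## References

[AB] D. Aldous and M. Brown, *Inequalities for rare events in time-reversible Markov chains I*, in Stochastic Inequalities, IMS Lecture Notes Monogr. Ser. 22 (1992), 1–16.

[B] E. Bolthausen, *Exact convergence rates in some martingale central limit theorems*, Ann. Probab. 10 (1982), 672–688.

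[LL] G. Lawler and V. Limic, *Random Walk: A Modern Introduction*, Cambridge University Press, 2010.

[MP] J. Miller and Y. Peres, *Uniformity of the uncovered set of random walk and cutoff for lamplighter chains*, Ann. Probab. 40 (2012), 535–577.

[MS] J. Miller and P. Sousi, *Uniformity of the late points of random walk on $\mathbb Z_n^d$ for $d\ge3$*, Probab. Theory Related Fields 167 (2017), 1001–1056; arXiv:1309.3265.

[OS] S. Olesker-Taylor and P. Sousi, *Chen–Stein method for the uncovered set of random walk on $\mathbb Z_n^d$ for $d\ge3$*, Electron. Commun. Probab. 25 (2020), no. 55; arXiv:1911.05581.

[PRS] A. Prévost, P.-F. Rodriguez and P. Sousi, *Phase transition for the late points of random walk*, arXiv:2309.03192.

[W] G. N. Watson, *Three triple integrals*, Quart. J. Math. Oxford 10 (1939), 266–276.
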